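# Extensive space-time chaos in Darcy–Boussinesq convection across a thin low-permeability layer

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that unforced convection in a layered porous medium can be extensively chaotic. For a nonempty open set of media made of finitely many flat layers, the topological entropy of the two-dimensional Darcy–Boussinesq system with large horizontal period $L$ lies between two positive multiples of $L$. In the infinite strip, every binary space-time pattern is realized by a bounded solution. The equations are autonomous and invariant under all horizontal translations, and the boundary data are constant. The construction rests on one layer whose thickness and permeability are small and comparable. Its effective interface law gives an explicit weakly nonlinear theory, whose coefficients we prescribe through the surrounding layers. Estimates uniform in $L$ then allow us to build lattices of chaotic clusters of convective pulses.

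## 1. Introduction

Buoyancy-driven flow in stratified rock governs heat transport in geothermal reservoirs and the dissolution of stored carbon dioxide; see [10, 13]. These formations are much wider than they are deep. For such extended flows, a fundamental question is whether chaos is *extensive*, that is, whether the entropy of the dynamics grows in proportion to the size of the domain.

The question goes back to Ruelle [16], who proved upper bounds with the expected large-volume behavior for viscous fluids. Collet and Eckmann [5] introduced the topological entropy per unit volume of a parabolic equation. For convection, extensivity is supported by simulations [7, 14], but rigorous lower bounds are scarce. They are available for coupled map lattices, following Bunimovich and Sinai [2], and were obtained by Zelik and Mielke [23] for a Swift–Hohenberg equation forced periodically in space and time. The closest result is that of Turaev and Zelik [21], who proved positive space-time entropy for a quintic complex Ginzburg–Landau equation with broken phase symmetry.

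For fluids in a fixed domain, Vakulenko [22] obtained strange attractors in a Boussinesq model with adjustable heat sources. Cadiot [3] recently gave a computer-assisted proof of chaos in Kolmogorov flow. Repeating a chaotic cell periodically does not increase its entropy, so such results give no growth with the volume. To our knowledge, extensivity has not been proved for any model of convection.

We consider the Darcy–Boussinesq system. Its attractors were studied in [6, 8] for homogeneous media, and the layered theory was developed in [4, 19]. Sha and Wang [20] proved that a layer of thickness $h$ and permeability $K_0$, with $K_0/h\to\alpha\in(0,\infty)$, becomes an interface on which
$$u_z=-\alpha[\![p]\!].$$
The same ratio appears in the physical study [10]. The paper [20] uses this law to simplify a given medium. We use it to design a medium, and we prove that the entropy $h_{\rm top}(L)$ of its global attractor satisfies
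$$cL\le h_{\rm top}(L)\le CL\qquad\text{for all large }L. \tag{1.1}$$

The argument has four parts. First, we give the thin layer a diffusivity of order $h^2$, so that it carries almost the whole density contrast. The limiting nonlinearity is then confined to the interface, and we can prescribe any number of critical modes and a triangular part of their interaction matrix. Second, we justify the amplitude equations in the $C^1$ sense, uniformly in $L$. Third, we construct a chaotic cluster of pulses for these equations. Finally, we assemble a lattice of clusters and obtain (1.1), together with a symbolic description of the solutions (Theorem 5.3).

The main obstacle is translation invariance, which lets clusters drift and collide. Following an idea of Turaev and Zelik [21], we spend part of the symbolic freedom on cancelling the drift. Our implementation resembles the blenders of Bonatti and Díaz [1]. A second obstacle is that the quadratic terms of the interface law produce only symmetrizable interactions, which conserve a weighted sum of the pulse positions. The buoyancy of the thin layer itself breaks this conservation law. We also borrow Schneider's mode filters [18] and the general strategy of realizing vector fields, due to Poláčik [15].

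Section 2 describes the model. Section 3 treats the thin-layer limit and constructs the medium. Section 4 contains the estimates that are uniform in $L$. Section 5 proves the main theorem, and Section 6 discusses its scope. Two auxiliary lemmas are proved in the Appendix.

## 2. The layered model

In $\Omega=\mathbb T_L\times(-H,H)$, consider
$$\boldsymbol u=-K(\nabla P+\phi\boldsymbol e_z),\qquad \nabla\cdot\boldsymbol u=0,\qquad \partial_t\phi+\boldsymbol u\cdot\nabla\phi=\nabla\cdot(D\nabla\phi).\tag{2.1}$$
The permeability $K$ and the diffusivity $D$ are positive step functions of $z$. The quantities $u_z$, $P$, $\phi$ and $D\partial_z\phi$ are continuous across the interfaces. At $z=\pm H$ we impose $u_z=0$ and $\phi=c_\pm$, with constants $c_+>c_-$.

The conduction profile satisfies $\phi_b'=\beta/D$ for a constant $\beta>0$. We call $(H,K,D,\beta)$ a *medium*. The function $\theta=\phi_b-\phi$ vanishes on the walls and satisfies
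$$\boldsymbol u=-K(\nabla p-\theta\boldsymbol e_z),\qquad \nabla\cdot\boldsymbol u=0,\qquad \partial_t\theta+\boldsymbol u\cdot\nabla\theta=\nabla\cdot(D\nabla\theta)+\frac\beta D u_z.\tag{2.2}$$
We abbreviate this as $\partial_t\theta=\mathcal L\theta+B(\theta,\theta)$, with $B$ bilinear and symmetric. The following facts are known [4, 19].

**Proposition 2.1.** *Weak solutions of (2.2) are global and unique, and define a continuous semigroup on $L^2(\Omega)$. This semigroup has a compact global attractor $\mathcal A_L$, which is the union of its bounded complete trajectories.*

We write $h_{\rm top}(L)$ for the topological entropy of the time-one map on $\mathcal A_L$.

Put $\rho=1/K$. A mode $\theta(z)e^{ikx}$ with $k\ne0$ induces the velocity $(iw'/k,w)e^{ikx}$, where
$$-k^{-2}(\rho w')'+\rho w=\theta,\qquad w(\pm H)=0.\tag{2.3}$$
The velocity vanishes for $k=0$. Thus $\mathcal L$ has the symbol
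$$\mathcal L_k\theta=(D\theta')'-k^2D\theta+\beta w/D.$$

The map $\theta\mapsto w$ preserves positivity. By the Krein–Rutman theorem, $\mathcal L_k$ has an algebraically simple real eigenvalue $\lambda(k)$, strictly to the right of the remaining spectrum. It is the only eigenvalue with a positive eigenfunction $e(k)$. It is even and analytic in $k$, and $\lambda(0)<0$. Let $e^*(k)$ be the adjoint eigenfunctional, normalized by $e^*(k)e(k)=1$.

**Definition 2.2.** A medium is *critical* if there are $\kappa_1,\dots,\kappa_m\in(\frac34,\frac54)$, with distinct sums $\kappa_i+\kappa_j$ $(i\le j)$, such that
$$\lambda(\kappa_i)=0,\qquad d_i:=-\tfrac12\lambda''(\kappa_i)>0,$$
and $\lambda(k)<0$ for all other $k\ge0$. In that case set
$$\theta_1=\sum_j a_je(\kappa_j)e^{i\kappa_jx}+\text{c.c.},\qquad \theta_2=-\mathcal L^{-1}B(\theta_1,\theta_1).$$
Applying $e^*(\kappa_i)$ to the coefficient of $e^{i\kappa_ix}$ in $2B(\theta_1,\theta_2)$ gives $a_i\sum_jg_{ij}|a_j|^2$. The real numbers $g_{ij}$ are the *Landau coefficients*.

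Changing the normalization of $e(\kappa_j)$ multiplies the $j$th column of $g$ by an arbitrary positive number.

## 3. The effective interface model and its coefficients

### 3.1. The thin-layer limit

Fix $\eta\in(0,1]$. In the layer $|z|<h/2$, take
$$K=h/\eta,\qquad D=h^2/\eta,\qquad\text{and set }\beta=h/\eta.$$
Above and below it, put $y=|z|-h/2\in(0,H_0)$ and take step functions $D=D_*(y)$ and $\rho=\rho_\pm(y)$.

Write $\theta=\Theta(x,\zeta,t)$ in the layer, with $\zeta=z/h$, and $\theta=\beta\vartheta_\pm$ outside it. Put $u_z=\beta W$ and $p=-\beta\varpi$. For the mode $k\ne0$, Darcy's law becomes
$$\begin{aligned}
W_\zeta&=h^2k^2\varpi/\eta,&\varpi_\zeta&=\eta(W-\Theta)&&\text{in the layer},\\
W_z&=k^2\varpi/\rho_\pm,&\varpi_z&=\rho_\pm W-\vartheta_\pm&&\text{outside},
\end{aligned}\tag{3.1}$$
with $W$ and $\varpi$ continuous. The transport equation becomes
$$\begin{aligned}
&\eta\,\partial_t\Theta+J(W,\Theta)=\Theta_{\zeta\zeta}+h^2\Theta_{xx}+W,\\
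&\partial_t\vartheta_\pm+\beta J(W,\vartheta_\pm)=\nabla\cdot(D_*\nabla\vartheta_\pm)+\beta W/D_*,\\
&\Theta=\beta\vartheta_\pm,\qquad \Theta_\zeta=D_*\partial_z\vartheta_\pm\qquad\text{at }\zeta=\pm\tfrac12.
\end{aligned}\tag{3.2}$$
Here $J(We^{ikx},fe^{ilx})=(Wf'-\frac lkW'f)e^{i(k+l)x}$, and primes refer to the local vertical variable.

These problems are posed on fixed intervals and are regular at $h=0$. At that value, $W$ equals a function $w(x,t)$ throughout the layer, and
$$[\![\varpi]\!]=\eta\Big(w-\int\Theta\,d\zeta\Big).$$
This is the finite-resistance law of [20], with an added term for the buoyancy of the layer.

For $k>0$, define $v_\pm$ and $\vartheta$ on $(0,H_0)$, vanishing at $H_0$, by
$$(\rho_\pm v_\pm')'=k^2\rho_\pm v_\pm,\quad v_\pm(0)=1;\qquad (D_*\vartheta')'=(k^2D_*+\lambda)\vartheta,\quad -D_*\vartheta'(0)=1.$$
Set
$$Z_\pm(k)=\int\rho_\pm(k^{-2}v_\pm'^2+v_\pm^2)\,dy,\qquad I_\pm(k,\lambda)=\int\vartheta v_\pm\,dy.$$
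Testing (3.1) at $h=0$ with $v_\pm$ gives, mode by mode,
$$(\eta+Z_++Z_-)w=\sum_\pm\int\vartheta_\pm v_\pm\,dy+\eta\int\Theta\,d\zeta.\tag{3.3}$$

Let $\Theta_\lambda$ solve $-\Theta_\lambda''+\eta\lambda\Theta_\lambda=1$ with $\Theta_\lambda(\pm\frac12)=0$. The dispersion relation of the limit problem is then $\mathcal D(k,\lambda)=0$, where
$$\mathcal D(k,\lambda)=\eta\Big(1-\int\Theta_\lambda\Big)+Z_++Z_-+\Theta_\lambda'(\tfrac12)(I_++I_-).$$
When $\lambda=0$ we omit it, and we write
$$\mathcal D(k)=\frac{11\eta}{12}+Z_++Z_--\frac{I_++I_-}2,\qquad \mathcal N(k)=\frac{I_+-I_-}{12},\qquad \mathcal S=\frac{\mathcal N}{\mathcal D}.$$

**Lemma 3.1.** *Let the values of the step functions $D_*,\rho_\pm$ depend continuously on a parameter in a compact set. The following hold as $h\to0$, uniformly in the parameter.*

*(i) If $\mathcal D(k)>0$ on a relatively closed subset of $(0,\infty)$, then $\lambda(k)<0$ on that subset for small $h$.*

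*(ii) Let $\lambda^0(k)$ be a continuous branch of simple real zeros of $\mathcal D(k,\cdot)$ over a compact interval. Assume that it lies to the right of the spectra of the diffusion problems for $\Theta$ and $\vartheta$ at $h=0$. Then $\lambda\to\lambda^0$ in $C^2$ on that interval.*

*(iii) Suppose that the media are critical along a sequence on which the parameter and the $\kappa_i$ converge. Assume that in the limit the sums remain distinct, $\mathcal D(\kappa_i)=0\ne\partial_\lambda\mathcal D(\kappa_i,0)$, and $\mathcal D\neq0$ at the sums and nonzero differences. Normalize $e(\kappa_i)$ by $W|_{\zeta=0}=1$. Then $g_{ij}\to M_{ij}/\partial_\lambda\mathcal D(\kappa_i,0)$, where*
$$\begin{aligned}
M_{ii}&=2\mathcal N(\kappa_i)\mathcal S(2\kappa_i)-\frac\eta{240},\\
M_{ij}&=4\mathcal N(\kappa_i)\big[\mathcal S(\kappa_i+\kappa_j)+\mathcal S(|\kappa_i-\kappa_j|)\big]-\frac\eta{120}\qquad(i\ne j).
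\end{aligned}\tag{3.4}$$

*Proof.* **Step 1. The linear problem.** Given a continuous $W$, solve the linear part of (3.2) with $\partial_t=\lambda$, and then solve (3.1) for a new $W$. This defines a compact operator $T_h(k,\lambda)$ on continuous functions.

At $h=0$ the system (3.2) is triangular: one solves a Dirichlet problem for $\Theta$, and then a flux problem for $\vartheta_\pm$. Hence $T_h$ is analytic in $(h,k,\lambda)$ near $h=0$, for $\lambda$ to the right of the two diffusion spectra. For such real $\lambda$ and small $h>0$, it preserves positivity.

The function $T_0W$ depends only on the values of $W$ in the layer, and it is constant there. By (3.3), the only nonzero eigenvalue of $T_0$ is therefore the simple eigenvalue
$$1-\frac{\mathcal D(k,\lambda)}{\eta+Z_++Z_-}.\tag{3.5}$$

In the setting of (ii), the implicit function theorem gives $\lambda_h(k)\to\lambda^0(k)$ in $C^2$ such that $1$ is an eigenvalue of $T_h(k,\lambda_h)$. The remaining spectrum is near zero, so the eigenfunction is positive. Hence $\lambda_h=\lambda$, which proves (ii).

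**Step 2. Stability at the other wavenumbers.** If $\lambda(k)\ge0$, its positive eigenfunction satisfies $W=T_h(k,\lambda(k))W\le T_h(k,0)W$. For (i), it is thus enough to show that $T_h(k,0)$ has spectral radius less than one. On compact sets of $k$ this follows from (3.5).

For extreme $k$ we estimate $\|T_h\|=\|T_h1\|_\infty$. Compare the response to $W=1$ with the response at $k=0$, and also integrate (3.2). This gives
$$0\le\Theta\le\tfrac18+O(h),\qquad \|\vartheta_\pm\|_{L^1}\le C\min(1,k^{-2}).$$
By the maximum principle, the part of $T_h1$ generated by $\Theta$ is at most $\sup\Theta$. The part $\widetilde W$ generated by $\vartheta_\pm$ attains its maximum in the outer regions. There the energy identity gives
$$\|\widetilde W\|_\infty^2\le k\int(k^{-2}\widetilde W'^2+\widetilde W^2)\le Ck\sum_\pm\|\vartheta_\pm\|_{L^1}\|\widetilde W\|_\infty.$$
Hence $\|T_h(k,0)\|\le\frac18+O(h)+C\min(k,k^{-1})$, and (i) follows.

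**Step 3. The Landau coefficients.** The $g_{ij}$ are the unique numbers for which an expansion $\theta_1+\theta_2+\theta_3$, with $\dot a_i=a_i\sum_j g_{ij}|a_j|^2$, can solve the equations through third order.

In the variables (3.1)–(3.2), this is a finite collection of boundary value problems that depend continuously on $h\ge0$. The second-order problems are invertible. The problems at $\kappa_i$ have one-dimensional kernel and cokernel. The term multiplying $\dot a_i$ is outside the range, because $\partial_\lambda\mathcal D\ne0$. Consequently $g_{ij}$ is continuous up to $h=0$, where we now compute it.

The steady inner equation is $w\Theta_\zeta=\Theta_{\zeta\zeta}+w$. Its solution is the classical exponential profile (compare [17]),
$$1-\Theta_\zeta=\frac{we^{w\zeta}}{2\sinh(w/2)}.$$
It follows that
$$-D_*\partial_y\vartheta_\pm(0)=\frac w2\pm\frac{w^2}{12}+O(w^4),\qquad \int\Theta\,d\zeta=\frac w{12}-\frac{w^3}{720}+O(w^5).$$
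Time derivatives first enter at third order, through the linear part. Thus, through third order, the nonzero modes of (3.3) read
$$(\partial_\lambda\mathcal D)\,\partial_tw+\mathcal Dw=\mathcal N(w^2)-\frac\eta{720}w^3,$$
where the symbols act as Fourier multipliers. The mean of $w$ is zero. Substitute $w_1=\sum_j a_je^{i\kappa_jx}+\text{c.c.}$ and the mean-free function $w_2=\mathcal S(w_1^2)$. The coefficient of $e^{i\kappa_ix}$ gives (3.4). ∎

### 3.2. Choice of the outer layers

**Proposition 3.2.** *Let $G$ be a real $m\times m$ matrix with $G_{ij}=-1$ for $i<j$, and let $\varepsilon_0,\omega_1,\dots,\omega_m>0$. There are a critical medium and a normalization of its eigenfunctions such that*
$$|d_i-1|<\varepsilon_0,\qquad |g_{ij}-G_{ij}|<\varepsilon_0.$$
*This medium is the limit, along a sequence $\delta\to0$, of media with the same interfaces for which $\lambda$ has local maxima $\lambda(\kappa_i^\delta)=-\delta^2\omega_i^2$, with $\kappa_i^\delta\to\kappa_i$.*

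*Proof.* **Step 1. A medium that is neutral at every wavenumber.** We temporarily allow $H_0=\infty$ and the coefficients
$$D_*=\sqrt y,\qquad \rho_\pm=c_0\sqrt y\,\big(1+\eta(\gamma_1\pm\gamma_2)\big),$$
with bounded smooth functions $\gamma_1,\gamma_2$. We solve the outer problems variationally in $H^1(\sqrt y\,dy)$. This space embeds in $L^2(dy)$ and has a trace at zero.

For $\eta=0$, scaling shows that $Z_\pm$ and $I_\pm$ are positive multiples of $k^{-3/2}$. Only $Z_\pm$ depends on $c_0$, and it does so linearly. Choose $c_0$ so that
$$Z_\pm=Z_0k^{-3/2},\qquad I_\pm=2Z_0k^{-3/2}.$$
Then $\mathcal D(k)=\mathcal N(k)=0$ for all $k$. Moreover, $\mu(k):=\partial_\lambda\mathcal D(k,0)|_{\eta=0}$ is positive, since $\partial_\lambda\vartheta<0$.

Let $v$ and $\vartheta$ be the outer solutions for $\rho=c_0\sqrt y$, $k=1$ and $\lambda=0$. Let $\tilde v$ be the decaying solution of $-(\rho\tilde v')'+\rho\tilde v=\vartheta$ with $\tilde v(0)=0$. A variation $\dot\rho$ changes $Z$ by $\int\dot\rho(v'^2+v^2)$. Testing the equation for the variation of $v$ with $\tilde v$ shows that it changes $I$ by $-\int\dot\rho(v'\tilde v'+v\tilde v)$. Therefore
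$$\begin{aligned}
\mathcal D(k)/\eta&=\tfrac{11}{12}+k^{-3/2}\big[(\Phi_1\star\gamma_1)(k)+O(\eta)\big],\\
\mathcal N(k)/\eta&=k^{-3/2}\big[(\Phi_2\star\gamma_2)(k)+O(\eta)\big],
\end{aligned}\tag{3.6}$$
where $(\Phi\star\gamma)(k)=\int_0^\infty\Phi(ky)\gamma(y)\,dy/y$ and
$$\Phi_1=y\rho\,\big[2(v'^2+v^2)+v'\tilde v'+v\tilde v\big],\qquad \Phi_2=-\tfrac16y\rho\,(v'\tilde v'+v\tilde v).$$
The errors in (3.6) are uniform in $k>0$, because rescaling $y$ preserves $\|\gamma_i\|_\infty$. By analyticity in $k$, the same bounds hold for derivatives on compact sets.

Both kernels are $O(\sqrt y)$ at zero and decay exponentially at infinity. Neither vanishes identically. Indeed, $\Phi_1\star1=2Z_0$, while $\rho v'\to-Z_0$ and $\rho\tilde v'\to2Z_0$ as $y\to0$. Hence Lemma A.1 applies to both, in the variable $\log k$.

**Step 2. The target symbols.** Choose $k_1,\dots,k_m$ close to $1$ with distinct sums. Let $\mathcal I_i\subset(\frac34,\frac54)$ be disjoint closed intervals centered at these points. Choose a smooth function $\mathcal D_1$ that

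- equals $\mu(k)(k-k_i)^2$ on $\mathcal I_i$;
- is positive elsewhere;
- equals $\frac{11}{12}+2Z_0k^{-3/2}$ outside a compact subset of $(0,\infty)$.

Take $b_i\in C_c^\infty(\frac34,\frac54)$ equal to $\mu$ on $\mathcal I_i$ and to zero on the other intervals. For small $q_0$ and all $q\in[-q_0,q_0]^m$, the function $\mathcal D_1+\sum q_ib_i$ is at least $ck^{-3/2}$ outside the intervals.

Next choose $\mathcal N_1\in C_c^\infty(0,\infty)$ that vanishes at the differences $|k_i-k_j|$ and takes values $\nu_i>0$ at $k_i$. Evaluate (3.4) with $\kappa_i=k_i$, $\mathcal D=\eta\mathcal D_1$ and $\mathcal N=\eta\mathcal N_1$. The values $\mathcal N_1(k_i+k_j)$ are still free, so we can arrange that $120M_{ij}/\eta=G_{ij}$ for $i\ge j$. For $i<j$ we then have
$$120M_{ij}/\eta=-1+\frac{\nu_i}{\nu_j}(G_{ji}+1).$$
This is arbitrarily close to $G_{ij}$ if $\nu_1\ll\dots\ll\nu_m$.

By Lemma A.1 and (3.6), we can choose $\gamma_1\in1+C_c^\infty$, affine in $q$, then $\gamma_2\in C_c^\infty$, and then $\eta$, so that
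$$k^{3/2}\Big(\mathcal D/\eta-\mathcal D_1-\sum q_ib_i\Big)\qquad\text{and}\qquad k^{3/2}(\mathcal N/\eta-\mathcal N_1)$$
are arbitrarily small, both uniformly and in $C^2(\mathcal I_i)$. In particular, $\mathcal D>0$ outside the intervals. On $\mathcal I_i$, the implicit function theorem gives a simple zero of $\mathcal D(k,\cdot)$ with
$$\lambda^0(k)/\eta=-(k-k_i)^2-q_i+\text{(an error arbitrarily small in }C^2).\tag{3.7}$$
The diffusion spectra in Lemma 3.1(ii) are bounded away from zero when $k\ge\frac34$, $\eta\le1$ and $D_*\ge\sqrt y$. Since $\lambda^0=O(\eta)$, it lies to their right. We now fix $\eta$.

**Step 3. Finitely many layers.** Truncation at a finite $H_0$ increases $Z_\pm$. By the maximum principle, it decreases $v_\pm$ and $\vartheta$. Thus it increases $\mathcal D(k)$ for every $k$. As $H_0\to\infty$, the variational solutions converge, locally uniformly for complex $(k,\lambda)$ near the relevant real values. All conclusions of Step 2 therefore persist for some finite $H_0$.

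Now replace the coefficients by their values at the right endpoints of a fine partition. The coefficients and their reciprocals converge in $L^1$. Hence the solutions of the associated first-order systems converge, locally uniformly in $(k,\lambda)$. Uniformly in the partition, at $\lambda=0$,
$$0\le v_\pm\le1,\qquad 0\le\vartheta\le2\sqrt{H_0},\qquad \int\sqrt y\,\vartheta\,dy\le k^{-2},\qquad Z_\pm\ge ck^{-2}.$$
So $I_\pm$ is bounded and tends to zero uniformly as $k\to\infty$. It follows that $\mathcal D>0$ outside a compact set independent of the partition. A fine partition thus preserves the conclusions of Step 2.

**Step 4. Positive thickness.** By Lemma 3.1, for small $h>0$ the true growth rate is negative outside the intervals and satisfies (3.7) on them. It has a unique nondegenerate maximum on $\mathcal I_i$, close to $k_i$. The maximum value is positive when $q_i=-q_0$ and negative when $q_i=q_0$.

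For small $\delta$, the Poincaré–Miranda theorem gives a parameter $q^\delta$ at which these values are $-\eta\delta^2\omega_i^2$. A subsequence of $q^\delta$ converges, and its limit defines a critical medium. By (3.7) and Lemma 3.1(iii), this medium has $d_i/\eta$ arbitrarily close to $1$ and $120\mu(1)g_{ij}/\eta$ arbitrarily close to $G_{ij}$.

Finally, divide $K$, $D$ and $\beta$ by $\eta$, which only rescales time, and multiply the eigenfunctions by $\sqrt{120\mu(1)}$. ∎

## 4. Estimates uniform in the horizontal period

Consider media with fixed interfaces that converge to a critical medium as $\delta\to0$, and assume that their local maxima satisfy $\delta^{-2}\lambda(\kappa_i^\delta)\to-\omega_i^2$. In the variables $X=\delta x$ and $\tau=\delta^2t$, the amplitude equations are
$$\partial_\tau A_i=d_i\partial_X^2A_i-\omega_i^2A_i+\mathcal C_i(A),\qquad \mathcal C_i(A)=A_i\sum_jg_{ij}|A_j|^2.\tag{4.1}$$
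Fix $T_0,R>0$. Let $\Psi$ be the time-$T_0$ map of (4.1) on $C^1(\mathbb T_{\delta L};\mathbb C^m)$. Let $\mathcal O_R$ be the set of data whose solutions have norm less than $R$ on $[0,T_0]$.

**Proposition 4.1.** *For small $\delta$ and every $L\ge\delta^{-2}$, there are a Banach space $Y$ and a local semiflow on $C^1(\mathbb T_{\delta L};\mathbb C^m)\times Y$ with the following properties, uniformly in $L$.*

*(i) Its time-$T_0$ map $\Psi_\delta$ is defined on $\mathcal O_R\times\{\|r\|_Y\le1\}$. The difference $\Psi_\delta(A,r)-(\Psi(A),0)$ and its derivative tend to zero uniformly there.*

*(ii) Each of these solutions defines a solution of (2.2), through a map $(A,r)\mapsto\theta$. In $L^\infty$,*
$$\theta=\delta\Big(\sum_iA_i(\delta x)\,e(\kappa_i)\,e^{ik_ix}+\text{c.c.}\Big)+o(\delta),\tag{4.2}$$
*where $k_i\in\frac{2\pi}L\mathbb Z$ and $|k_i-\kappa_i^\delta|\le\pi\delta^2$.*

*Proof.* **Step 1. Function spaces.** Write $\mathrm{Op}(M)$ for the horizontal Fourier multiplier with symbol $M$. Decompose $f=\sum_{n\in\mathbb Z}f_n$ by a smooth partition of unity subordinate to the frequency intervals $(n-1,n+1)$. Define
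$$\|f\|_{V_0}=\sum_n\|f_n\|_{L^\infty_xL^2_z},\qquad \|f\|_V=\sum_n\Big(\|\partial_zf_n\|_{L^\infty_xL^2_z}+\langle n\rangle\|f_n\|_{L^\infty_xL^2_z}\Big),$$
where elements of $V$ vanish on the walls. Then $V\subset L^\infty$. The norm of a multiplier on the $n$th block is controlled by the $C^2$ norm of its symbol on $[n-2,n+2]$. We regard periodic functions as functions on $\mathbb R$, so no constant depends on $L$.

For $k$ in a narrow strip about the real axis, the energy estimate for (2.3) gives $\|\boldsymbol u\|_{L^2_z}\le C\|\theta\|_{L^2_z}$. Since $(\rho w'/k)'=k(\rho w-\theta)$, we also have $\|\boldsymbol u\|_{L^\infty_z}\le C\langle k\rangle\|\theta\|_{L^2_z}$. Cauchy's formula bounds the $k$-derivatives. Hence $B:V\times V\to V_0$ is bounded.

Choose even nonnegative cutoffs $\chi^-,\chi,\chi^+$ equal to one near the points $\pm\kappa_i$, each equal to one on the support of the preceding one. Take their supports in $\pm(\frac34,\frac54)$, and so small that they contain no value $\kappa_a+\kappa_b-\kappa_c$ with $c\notin\{a,b\}$. A subscript $i$ will denote the part near $+\kappa_i$. Using the eigenfunctions of the $\delta$th medium, put
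$$E=\mathrm{Op}(\chi ee^*),\qquad \widetilde{\mathcal L}=\mathcal L-\mathrm{Op}(\chi^-ee^*).$$

The spectral bound of $\widetilde{\mathcal L}_k$ is uniformly negative on compact sets of $k$. For large $|\mathrm{Re}\,k|$ in the strip, $\mathcal L_k$ is an $O(|k|)$ perturbation of a self-adjoint diffusion operator bounded above by $-c|k|^2$. Duhamel's and Cauchy's formulas therefore give
$$\|e^{t\widetilde{\mathcal L}}\|_{V\to V}+t^{1/2}\|e^{t\widetilde{\mathcal L}}\|_{V_0\to V}\le Ce^{-ct}.\tag{4.3}$$
Let $Y$ be the space of real $L$-periodic $r\in V$ with $\mathrm{Op}(\chi^-ee^*)r=0$. The operators $\mathcal L$ and $\widetilde{\mathcal L}$ agree on $Y$.

**Step 2. An exact decomposition.** Define
$$\theta_1=\sum_i\mathrm{Op}(\chi_i^+e)\big[A_i(\delta x)e^{ik_ix}\big]+\text{c.c.},\qquad \theta_2=-\widetilde{\mathcal L}^{-1}B(\theta_1,\theta_1),$$
$$\theta=\delta\theta_1+\delta^2\theta_2+\delta^{5/2}r,\qquad \mathcal R=\delta^{-3}\big[B(\theta,\theta)-\delta^2B(\theta_1,\theta_1)\big].$$
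The frequencies of $\theta_2$ avoid the cutoffs, so $\mathcal L\theta_2=-B(\theta_1,\theta_1)$. Define $\Pi$ by
$$(\Pi f)_i(\delta x)=e^{-ik_ix}\,\mathrm{Op}(\chi_ie^*)f.$$
Extend $\lambda$ from the support of $\chi_i^+$ to a smooth function $\lambda_i$ on $\mathbb R$ with $-C\le\lambda_i''\le-c$. Let $\Lambda_i=\delta^{-2}\lambda_i(k_i-i\delta\partial_X)$. The semiflow is defined by
$$\begin{aligned}
\partial_\tau A&=\Lambda A+\Pi\mathcal R,\\
\delta^2\partial_\tau r&=\widetilde{\mathcal L}r+\delta^{1/2}(1-E)\mathcal R+2\delta^{-1/2}\widetilde{\mathcal L}^{-1}B(\theta_1,\mathcal L\theta_1+\delta^2E\mathcal R).
\end{aligned}\tag{4.4}$$
The second equation preserves $Y$. The first gives $\partial_t\theta_1=\mathcal L\theta_1+\delta^2E\mathcal R$, so the last term in (4.4) equals $-\delta^{-1/2}\partial_t\theta_2$. Adding the equations, we obtain
$$\partial_t\theta=\delta\mathcal L\theta_1+\delta^{5/2}\mathcal Lr+\delta^3\mathcal R=\mathcal L\theta+B(\theta,\theta).$$

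**Step 3. Passage to the limit.** For a smooth compactly supported symbol $M$, the mean value theorem applied to the convolution gives
$$\big\|\mathrm{Op}(M)[a(\delta x)e^{ikx}]-M(k)a(\delta x)e^{ikx}\big\|_{L^\infty_x}\le C\delta\|a'\|_\infty.\tag{4.5}$$
This yields (4.2) for bounded $(A,r)$. Since $\lambda(k_i)=O(\delta^2)$, it also yields $\|\mathcal L\theta_1\|_V\le C\delta\|A\|_{C^1}$. Thus, on bounded sets, the forcing in the $r$ equation and its derivative are $O(\delta^{1/2})$ in $V_0$.

Next, $\mathcal R=2B(\theta_1,\theta_2)+O(\delta^{1/2})$. Apply (4.5) to each multiplier in the trilinear expression $2\Pi B(\theta_1,\theta_2)$. By Definition 2.2, the map $\Pi\mathcal R-\mathcal C(A)$ and its derivative tend to zero uniformly on bounded sets, as maps from $C^1\times Y$ to $C^0$.

After a frequency shift of size $O(\delta)$, the symbol $p_\delta$ of $\Lambda_i$ satisfies
$$p_\delta(\xi)\le-c\xi^2,\qquad |p_\delta'(\xi)|\le C|\xi|,\qquad p_\delta\to-d_i\xi^2-\omega_i^2\ \text{ in }C^1_{\rm loc}.$$
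Rescale $\xi$ by $\sqrt\tau$, and bound the $L^1$ norm of a kernel by the $H^1$ norm of its symbol. This gives
$$\|e^{\tau\Lambda}\|_{C^1\to C^1}+\tau^{1/2}\|e^{\tau\Lambda}\|_{C^0\to C^1}\le C\qquad(0<\tau\le T_0).$$
It also gives convergence to the linear semigroup of (4.1), in both operator norms, for each $\tau>0$.

Now compare the Duhamel formulas for (4.4) and (4.1). As long as $(A,r)$ stays in a fixed large ball, (4.3) gives
$$\|r(\tau)\|\le Ce^{-c\tau/\delta^2}+C\delta^{1/2}.$$
The difference of the free evolutions of $A$ is bounded and tends to zero for each $\tau>0$. Dominated convergence and the singular Grönwall inequality then show that the difference of the Duhamel integrals tends to zero uniformly on $[0,T_0]$. This closes the bound on $(A,r)$ and gives convergence at time $T_0$. The same argument applies to the linearized equations, which proves (i). ∎

The upper bound in (1.1) holds for every medium. We derive it by the method of short trajectories [12].

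**Proposition 4.2.** *For every medium there is a constant $C$ such that $h_{\rm top}(L)\le CL$ for all $L\ge1$.*

*Proof.* On $\mathcal A_L$, the maximum principle gives $c_-\le\phi\le c_+$. The stream function $\psi$ vanishes on the walls and solves $-\nabla\cdot(\rho\nabla\psi)=\partial_x\theta$. Test this equation with $\psi e^{-a\,\mathrm{dist}(x,x_0)}$ for small $a$. It follows that $\boldsymbol u$ is bounded in $L^2$ on each cell of unit width, uniformly in $L$.

The difference of two trajectories satisfies
$$\partial_t\tilde\phi=\nabla\cdot\big(D\nabla\tilde\phi-\boldsymbol u_1\tilde\phi-\tilde{\boldsymbol u}\phi_2\big),\qquad \|\tilde{\boldsymbol u}\|_{L^2}\le C\|\tilde\phi\|_{L^2}.$$
Write $\|\cdot\|_*$ for the norm of $L^2(0,1;L^2)$. The energy inequality gives $\|\tilde\phi\|_{L^2(1,2;H^1)}\le C\|\tilde\phi\|_*$.

Let $P_n$ be a smooth cutoff to horizontal frequencies $|k|\lesssim n$, composed with the projection onto the first $n$ vertical sine modes. Its rank is at most $Cn^2L$, and $\|(1-P_n)f\|_{L^2}\le Cn^{-1}\|f\|_{H^1_0}$. The kernel of $P_n\nabla\cdot$ is bounded by $C_n\langle x-x'\rangle^{-2}$. The local bound on $\boldsymbol u_1$ therefore gives
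$$\|\partial_tP_n\tilde\phi\|_{L^2(1,2;L^2)}\le C_n\|\tilde\phi\|_*.$$

Take $n$ large, and then compose $P_n$ with averaging over a fine partition in time. We obtain an operator $Q$ of rank at most $CL$ such that
$$\|(1-Q)\tilde\phi(\cdot+1)\|_*\le\tfrac12\|\tilde\phi\|_*,\qquad \|Q\tilde\phi(\cdot+1)\|_*\le C\|\tilde\phi\|_*.$$
Hence the time shift of any set of trajectories of diameter $d$ splits into at most $e^{CL}$ sets of diameter at most $d$. The norm $\|\cdot\|_*$ induces the usual topology on the compact set $\mathcal A_L$, so the bound follows. ∎

## 5. Space-time chaos

### 5.1. A chaotic cluster of pulses

Put
$$Q_\omega(X)=\omega\,\mathrm{sech}\,\omega X,\qquad F_{\omega\omega'}=\frac{(Q_\omega^2*Q_{\omega'}^2)'}{2\|Q_\omega'\|_{L^2}^2},\qquad F=F_{11}.$$
Each $F_{\omega\omega'}$ is odd, analytic and exponentially decaying. The Fourier transform of $\mathrm{sech}^2$ is positive, so $F_{\omega\omega'}'(0)<0$ and $\widehat F$ vanishes only at zero. The pulse positions will obey
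$$\dot\xi_i=\sum_{j\ne i}\alpha_{ij}F_{\omega_i\omega_j}(\xi_i-\xi_j),\qquad\text{with }\alpha_{ij}=-a_j<0\text{ for }i<j.\tag{5.1}$$
The constraint on $\alpha$ reflects the constraint on $G$ in Proposition 3.2.

We use a model horseshoe with eight symbols $\sigma=(b,v)\in\{0,1\}\times\{\pm1\}^2$. Choose points $u_\sigma\in[-\frac12,\frac12]$ at mutual distance at least $\frac18$. In $\mathbb R\times\mathbb R^2\times\mathbb R^{m-3}$, with the maximum norm, set
$$\begin{aligned}
R_\sigma&=\{|u-u_\sigma|\le\tfrac1{50},\ |c|\le3,\ |s|\le1\},\\
f_\sigma(u,c,s)&=\big(100(u-u_\sigma),\ c+v,\ (u_\sigma+\tfrac{s_1}{100},0,\dots,0)\big).
\end{aligned}\tag{5.2}$$
The bit $b$ will be prescribed. The signs $v$ will correct the two neutral coordinates $c$, which are the clock and the position of the cluster.

**Lemma 5.1.** *There are $m$, numbers $\omega_i\in\{1,2\}$, a system (5.1), a time $T$, and smooth coordinates $(u,c,s)$ on an open subset of $\mathbb R^m$, such that the time-$T$ map is within $\frac1{200}$ of $f_\sigma$ in $C^1(R_\sigma)$ for every $\sigma$.*

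*Proof.* **Step 1. A flow of four positions.** The eight rectangles in the $(u,s_1)$ plane are disjoint, and so are their images under (5.2). By the disc theorem [11, Chapter 8], a compactly supported isotopy of the plane realizes all eight affine maps.

Introduce a clock $\varsigma\in\mathbb R/\mathbb Z$ and a position $x$. Define a smooth vector field, independent of $x$, as follows.

- For $|\varsigma|\le\frac14$, only the clock moves, with unit speed.
- For $\frac14\le\varsigma\le\frac12$, the clock has unit speed and the isotopy is performed.
- For $\frac12\le\varsigma\le\frac34$, the point $(u,s_1)$ is frozen. Over the $\sigma$th image rectangle, this passage takes time $\frac14-\frac{v_1}{20}$ and increases $x$ by $v_2$.

With $c=(20\varsigma,x)$, the time-one map is (5.2) in dimension four.

Let $\hat\xi=(\xi_1,\dots,\xi_4)$ and $x=\xi_1$. Embed the solid torus of the variables $(\varsigma,u,s_1)$ in a unit ball of gaps $(\xi_2-\xi_1,\xi_3-\xi_2,\xi_4-\xi_3)$, centered at $(R_0,R_0,R_0)$. Cut off the field away from the relevant trajectories. We obtain a translation-invariant field $\mathcal V$ on the set $\mathcal K$ of all $\hat\xi$ whose gaps lie in the closed ball.

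Call a function *equivariant* if it commutes with common translations of the positions. Since $F$ decays and $F'(0)\ne0$, for large $R_0$ and $T$ the implicit function theorem gives smooth equivariant functions $z_l$, close to $\xi_l$, with
$$-\sum_{l=1}^4F\big(\xi_i-z_l(\hat\xi)\big)=T^{-1}\mathcal V_i(\hat\xi),\qquad i=1,\dots,4.\tag{5.3}$$

**Step 2. Slaved positions.** A *cascade* is a finite list of smooth equivariant functions $y_i$ on $\mathcal K$, with labels $\omega_i\in\{1,2\}$, subject to two conditions. For $i\le4$, we have $y_i=\xi_i$ and $\omega_i=1$. For $i>4$, some combination
$$\sum_{j<i}b_{ij}F_{\omega_i\omega_j}(\xi_i-\xi_j)\tag{5.4}$$
vanishes at $\xi=y(\hat\xi)$ and has negative $\xi_i$-derivative there.

Cascades can be concatenated. A copy of any member, with either label, can be appended. Let $\mathcal Y_0$ be the set of all members with label $1$, and let $\mathcal Y$ be the set of smooth functions in its $C^1$ closure. We claim that $\mathcal Y$ contains every smooth equivariant function.

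The functions $F_{11}$ and $F_{12}$ are not proportional, so their Wronskian has isolated zeros. At any other point $t$, some combination of them has value $0$ and slope $-1$. Using $y\in\mathcal Y_0$ and its copy with label $2$, we conclude that $y+t\in\mathcal Y_0$.

The translates $F(\cdot-t)$, for these $t$, span a dense subspace of $C^2_{\rm loc}$. Indeed, a compactly supported distribution that annihilates them has zero Fourier transform. The implicit function theorem now gives the following rule. If $y$ is smooth and equivariant, $y_l\in\mathcal Y$, and smooth functions $p_l$ satisfy
$$\sum_lp_l(y-y_l)=0,\qquad \sum_lp_l'(y-y_l)<0,$$
then $y\in\mathcal Y$.

Linear choices of $p_l$ show that $\mathcal Y$ is closed under affine combinations. Thus $\mathcal Y-\xi_1$ is a vector space containing the gaps. Let $f$ be an increasing diffeomorphism of $\mathbb R$ and let $y_1\in\mathcal Y$. The function $y=\xi_1+f(y_1-\xi_1)$ satisfies
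$$(y-\xi_1)-f^{-1}(y-\xi_1)-(y-y_1)=0,$$
so the rule gives $y\in\mathcal Y$.

On a compact interval, every smooth function is a difference of two such $f$. Hence $\mathcal Y-\xi_1$ contains the constants and is closed under squaring. It therefore contains all polynomials in the gaps, and the claim follows.

**Step 3. Closing the loop.** Choose a cascade, of length $m$, whose last four members have label $1$ and approximate $z_1,\dots,z_4$ in $C^1$. For a large number $\Gamma$, define (5.1) by

- $\alpha_{ij}=0$ for $j<i\le4$;
- $\alpha_{ij}=\Gamma b_{ij}$ for $j<i$ and $i>4$;
- $a_j=1$ for the last four indices, and $a_j=\Gamma^{-1}$ for the others.

This is a slow–fast system with slow variable $\hat\xi$ and critical manifold $\xi=y(\hat\xi)$. By (5.4), the fast Jacobian is triangular with negative diagonal. By (5.3), the reduced field is as close as we wish to $T^{-1}\mathcal V$ in $C^1$.

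By Fenichel's theorem [9], a compact piece of a normally attracting critical manifold persists smoothly, together with its stable fibration. Consequently, on a fixed thin tube $|\xi_i-y_i(\hat\xi)|\le r_0$, the time-$T$ map converges in $C^1$ as $\Gamma\to\infty$. Its limit is the projection to $\hat\xi$, followed by the reduced time-$T$ map and the lift to the critical manifold. We take $(\xi_i-y_i(\hat\xi))/r_0$, for $i>4$, as the remaining coordinates $s$. ∎

### 5.2. Weakly coupled clusters

Fix the data of Lemma 5.1 and consider
$$\partial_\tau A_i=\partial_X^2A_i-\omega_i^2A_i+2|A_i|^2A_i+\varepsilon A_i\sum_{j\ne i}\alpha_{ij}|A_j|^2.\tag{5.5}$$
We work in the completion $\mathcal X$ of $C_c^\infty(\mathbb R;\mathbb C^m)$ under the norm $\sup_X\langle X\rangle^2(|A|+|A'|)$. For $\varepsilon=0$, the functions
$$Q(\xi,\varphi)=\big(Q_{\omega_i}(X-\xi_i)e^{i\varphi_i}\big)_{i\le m}$$
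are equilibria. Let $\mathcal B\subset\mathbb R^m$ be a closed box whose interior contains the trajectories of (5.1) of length $T$ that start in the sets $R_\sigma$. Let $S_\varepsilon$ be the time-$T_0$ map of (5.5). All products carry the maximum norm.

**Proposition 5.2.** *There are $T_0,\varepsilon,\varrho_0,R_1>0$, an integer $n_0$, and a bounded neighborhood $\mathcal U$ of $\{Q(\xi,\varphi):\xi\in\mathcal B\}$ with the following property. Let $N\ge1$, let $Y$ be a Banach space, and let $\mathbf F$ be a map on $\mathcal U^N\times\{\|r\|_Y\le1\}$ that is within $\varepsilon^2$ of $(S_\varepsilon,\dots,S_\varepsilon,0)$ in $C^1$.*

*Then each $b\in\{0,1\}^{\mathbb Z_N\times\mathbb Z}$ has an associated complete orbit of $\mathbf F$. If $b_{jn}\ne b'_{jn}$, the $j$th components of the two orbits at step $nn_0$ differ by at least $\varrho_0$ at some point $|X|\le R_1$.*

*Proof.* All constants below are independent of $N$ and $Y$.

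**Step 1. Coordinates near a cluster.** Up to a phase and a translation, the linearization at $Q$ splits into the self-adjoint operators
$$\partial_X^2-\omega^2+6Q_\omega^2,\qquad \partial_X^2-\omega^2+2Q_\omega^2.$$
Their eigenvalues above $-\omega^2$ are $\{3\omega^2,0\}$ and $\{0\}$, respectively. These are simple, and the kernels are spanned by $Q_\omega'$ and $Q_\omega$.

On $\mathcal X$, the linearized semigroup is a compact perturbation of $e^{\tau(\partial_X^2-\omega^2)}$, whose norm is at most $C(1+\tau)e^{-\omega^2\tau}$. Since $\mathcal X\subset L^2$, the manifold of equilibria is normally hyperbolic in $\mathcal X$.

Trivialize the stable and unstable bundles over $\mathcal B$, and extend the trivialization to all $\varphi$ by phase rotation. This gives smooth coordinates $(\zeta,y)$, with $\zeta=(\xi,\varphi)$ and $y=(y^s,y^u)$. In these coordinates, $S_0$ has the form
$$\zeta\mapsto\zeta+O(|y|^2),\qquad y\mapsto\big(M^s(\zeta)y^s,M^u(\zeta)y^u\big)+O(|y|^2).$$
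Choose $T_0$ so that $\|M^s\|$ and $\|(M^u)^{-1}\|$ are at most $\frac14$. Then choose $\mathcal U$ so that $S_\varepsilon$ is smooth there, with bounded derivatives, for small $\varepsilon$.

By Duhamel's formula, the tangential part of $\partial_\varepsilon S_\varepsilon(Q)$ at $\varepsilon=0$ is $T_0$ times the $L^2$ projection of the coupling term onto the kernel. Its phase components vanish. Its $\xi_i$ component is
$$-\frac{T_0}{\|Q_{\omega_i}'\|^2_{L^2}}\sum_{j\ne i}\alpha_{ij}\int(Q_{\omega_i}Q_{\omega_i}')(X-\xi_i)\,Q_{\omega_j}^2(X-\xi_j)\,dX,$$
which is $T_0$ times the right side of (5.1).

**Step 2. An invariant graph.** Use these coordinates in each factor, and include $r$ in $y^s$. Lift the phases to real variables. Extend all coefficient functions by retracting each $\xi$ onto $\mathcal B$. Then $\mathbf F$ takes the form
$$(\zeta,y)\mapsto\big(\zeta+f(\zeta,y),\ M(\zeta)y+g(\zeta,y)\big).$$
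The functions $f,g$ and their Lipschitz constants in $\zeta$ are $O(\varepsilon+|y|^2)$. Their Lipschitz constants in $y$ are $O(\varepsilon+|y|)$.

Consider functions $\gamma(\zeta)$, periodic in the phases, with $\|\gamma\|_\infty\le C_1\varepsilon$ and $\mathrm{Lip}\,\gamma\le C_2\varepsilon$. The map $G_\gamma=\mathrm{id}+f(\cdot,\gamma)$ is invertible. The graph of $\gamma$ is invariant if
$$\gamma^s=\big(M^s\gamma^s+g^s(\cdot,\gamma)\big)\circ G_\gamma^{-1},\qquad \gamma^u=(M^u)^{-1}\big(\gamma^u\circ G_\gamma-g^u(\cdot,\gamma)\big).$$
Choose $C_1$ large, then $C_2$ large, and then $\varepsilon$ small. The right sides preserve this class and define a contraction in the supremum norm. Let $\gamma$ be the fixed point.

**Step 3. The dynamics on the graph.** On the graph, terms quadratic in $y$ have size and Lipschitz constant $O(\varepsilon^2)$. Step 1 therefore gives
$$G_\gamma=\mathrm{id}+\varepsilon T_0\mathbf V+O(\varepsilon^2)$$
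in the supremum and Lipschitz norms. Here $\mathbf V$ is the product of $N$ copies of (5.1), with stationary phases. The flow of $\mathbf V$ for time $\varepsilon T_0$ has the same expansion.

Put $n_0=\lfloor T/(\varepsilon T_0)\rfloor$. By the discrete Grönwall inequality, $G_\gamma^{n_0}$ differs from the time-$T$ flow by $O(\varepsilon)$ in both norms, on each product of sets $R_\sigma$. The intermediate positions stay in $\mathcal B$, so the retraction plays no role. For small $\varepsilon$, Lemma A.2 gives forward orbits with any prescribed bits.

Start these orbits at steps tending to $-\infty$. The graph over $\mathcal B^N$ is compact modulo the phase periods, so a diagonal argument gives complete orbits. Different bits force positions that differ by a fixed amount. The corresponding profiles $|Q(\xi,\varphi)|$ then differ by a fixed amount at one of the pulse centers. The normal correction is $O(\varepsilon)$, which gives $\varrho_0$ and $R_1$. ∎

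### 5.3. Extensivity of the entropy

**Theorem 5.3.** *There are a choice of finitely many flat interfaces, a nonempty open set of values of $(K,D,\beta)$, and constants $\ell_0,T_*,\varrho,L_0>0$ such that the following hold for each of these media.*

*(i) Let $L\ge L_0$, and divide $\Omega$ into $N=\lfloor L/\ell_0\rfloor$ vertical cells $\Omega_j$ of equal width. Every $b\in\{0,1\}^{\mathbb Z_N\times\mathbb Z}$ has an associated complete trajectory $\theta^b$ in $\mathcal A_L$, and*
$$b_{jn}\ne b'_{jn}\quad\Longrightarrow\quad\|\theta^b(nT_*)-\theta^{b'}(nT_*)\|_{L^2(\Omega_j)}\ge\varrho.\tag{5.6}$$

*(ii) There is a constant $C$ such that, for all $L\ge L_0$,*
$$\frac{\log2}{2\ell_0T_*}\,L\le h_{\rm top}(L)\le CL.$$

*(iii) In the strip $\mathbb R\times(-H,H)$, divided into cells of width $\ell_0$, there are uniformly bounded solutions $\theta^b$, defined for all times and indexed by $b\in\{0,1\}^{\mathbb Z^2}$, that satisfy (5.6). In particular, the topological entropy per unit length is at least $(\log2)/(\ell_0T_*)$.*

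*Proof.* **Step 1. The medium.** Fix the constants of Proposition 5.2. The matrix of cubic coefficients in (5.5) has the form $G\,\mathrm{diag}(\varepsilon a_j)$, with $G_{ij}=-1$ for $i<j$. Apply Proposition 3.2 and renormalize the eigenfunctions. We obtain a critical medium whose amplitude system (4.1) has coefficients as close as we wish to those of (5.5).

The heat semigroup on $\mathcal X$ depends continuously on the diffusivity, in operator norm. We may therefore assume that the time-$T_0$ map of (4.1) is within $\varepsilon^2/4$ of $S_\varepsilon$ in $C^1(\mathcal U)$.

**Step 2. The lattice.** Let $\ell$ be large, $\ell'\in[\ell,2\ell]$ and $N\ge1$. Extend $\mathbf A=(A^j)\in\mathcal X^N$ periodically in $j$, and put
$$\Sigma\mathbf A=\sum_{j\in\mathbb Z}A^j(\cdot-j\ell').$$
Choose $\psi\in C_c^\infty(-\frac23,\frac23)$ whose integer translates sum to one. For an $N\ell'$-periodic function $A$, put
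$$(\mathsf RA)^j(X)=\psi(X/\ell')\,A(X+j\ell').$$
Then $\Sigma\mathsf R=\mathrm{id}$, $\|\Sigma\|\le C$ and $\|\mathsf R\|\le C\ell^2$, as operators between $\mathcal X^N$ and $C^1(\mathbb T_{N\ell'})$.

Consider $N$ copies of (4.1), with the coupling term
$$\mathsf R\big[\mathcal C(\Sigma\mathbf A)-\Sigma\big((\mathcal C(A^j))_j\big)\big]$$
added to the right side. For any solution, $\Sigma\mathbf A$ solves (4.1) exactly.

On $|X|\le\frac23\ell'$, the $j$th cluster is $O(\langle X\rangle^{-2})$ and the other clusters sum to $O(\ell^{-2})$. The same bounds hold for their $X$-derivatives. Every term in the bracket contains one of these other clusters. Hence the coupling and its derivative are $O(\ell^{-2})$ on bounded subsets of $\mathcal X^N$, uniformly in $N$.

Fix $\ell$ so large that the time-$T_0$ map $\mathbf S$ of the coupled system is within $\varepsilon^2/2$ of $(S_\varepsilon,\dots,S_\varepsilon)$ in $C^1$. We also require that $\ell>4R_1$, and that the other clusters contribute less than $\varrho_0/4$ on $|X|\le R_1$. Note that $\Sigma\mathbf S=\Psi\Sigma$, and that $\Sigma\,\mathcal U^N\subset\mathcal O_R$ for a fixed $R$.

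**Step 3. Transfer to the convection problem.** Set
$$\ell_0=\ell/\delta,\qquad L_0=\max(\ell_0,\delta^{-2}),\qquad T_*=n_0T_0/\delta^2.$$
For $L\ge L_0$, the number $\ell'=\delta L/N$ lies in $[\ell,2\ell]$. Write $\Psi_\delta=(\Psi^A_\delta,\Psi^r_\delta)$ for the map in Proposition 4.1, and define
$$\mathbf F(\mathbf A,r)=\Big(\mathbf S(\mathbf A)+\mathsf R\big[\Psi^A_\delta(\Sigma\mathbf A,r)-\Psi(\Sigma\mathbf A)\big],\ \Psi^r_\delta(\Sigma\mathbf A,r)\Big).$$
Then $(\Sigma,\mathrm{id})\circ\mathbf F=\Psi_\delta\circ(\Sigma,\mathrm{id})$. Since $\ell$ is fixed, Proposition 4.1 shows that $\mathbf F$ satisfies the hypothesis of Proposition 5.2 for small $\delta$, uniformly in $L$. Its complete orbits give bounded complete solutions $\theta^b$ of (2.2), and these lie in $\mathcal A_L$.

Center $\Omega_j$ at $x=jL/N$. If $b_{jn}\ne b'_{jn}$, the two amplitudes differ by at least $\varrho_0/2$ at some $x_0$ in the middle half of that cell. They vary by $O(\delta)$ on $|x-x_0|\le1$. The functions $e(\kappa_i)e^{\pm i\kappa_ix}$ are linearly independent on a unit interval. By (4.2), the $L^2$ distance between the two solutions is therefore at least $c\delta-o(\delta)$. Fixing a small $\delta$ gives (5.6).

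The argument used only the convergence of the media and the condition $\delta^{-2}\lambda(\kappa_i^\delta)\to-\omega_i^2$. Both persist if the values of $K$, $D$ and $\beta$ are changed by less than $\delta^3$. This gives the open set and proves (i).

**Step 4. Entropy and the infinite strip.** By (5.6), there are $2^{Nn}$ trajectories that are pairwise $\varrho$-separated within $n$ periods. Hence $h_{\rm top}(L)\ge N(\log2)/T_*$. Together with Proposition 4.2, this proves (ii).

For (iii), take $L=N\ell_0$ and repeat periodically the $N$ central columns of $b$. The resulting solutions are bounded in $V$, uniformly in $N$, $b$ and $t$. Their velocities and pressure gradients are thus bounded, and their time derivatives are bounded in $H^{-1}_{\rm loc}$. They are therefore precompact in $C_{\rm loc}(\mathbb R;L^2_{\rm loc})$.

Let $N\to\infty$ along one ultrafilter, simultaneously for all $b$. Strong convergence of $\theta$ and weak convergence of $\boldsymbol u$ allow passage to the limit in (2.2). The inequality (5.6) is preserved. A block of $J$ cells and $n$ periods then carries $2^{Jn}$ separated solutions, which gives the stated entropy per unit length. ∎

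## 6. Concluding remarks and outlook

Steady, horizontally uniform boundary data can sustain porous-medium convection whose entropy is proportional to the width of the domain. The thin layer has two roles in the proof. Its finite conductance reduces the weakly nonlinear problem to a scalar equation on the interface. Its buoyancy supplies the term $-\eta/120$ in (3.4), which lets the last pulses of a cascade act on the first ones.

In our media the conduction state is linearly stable, since $\sup_k\lambda(k)<0$. The chaos is thus subcritical, and it consists of localized patches on a quiescent background.

The theorem has limits. The media are specially designed, and we make no claim for a homogeneous medium. The solutions we construct are unstable, so the result concerns topological entropy and does not produce a physical measure with extensive entropy. It would be interesting to obtain such a measure, and to prove a lower bound proportional to the horizontal area in three dimensions.

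## Appendix A. Two auxiliary lemmas

The first lemma is a variant of Wiener's approximation theorem.

**Lemma A.1.** *Let $\Phi\not\equiv0$ be continuous on $\mathbb R$, with $|\Phi(t)|\le Ce^{-c|t|}$. Then $\{\Phi*\gamma:\gamma\in C_c^\infty\}$ is dense in $C_0^2(\mathbb R)$.*

*Proof.* A functional on $C_0^2$ is a sum of derivatives of finite measures, so its Fourier transform is continuous. If it annihilates every $\Phi*\gamma$, this transform vanishes wherever $\widehat\Phi(-\cdot)\ne0$. That set is dense, because $\widehat\Phi$ is analytic and not identically zero. Hence the functional is zero. ∎

The second lemma keeps the neutral coordinates of (5.2) bounded.

**Lemma A.2.** *Let $f$ be defined on all the sets $R_{\sigma_1}\times\dots\times R_{\sigma_N}\times\mathbb R^p$. Suppose that on each of them, $f-(f_{\sigma_1},\dots,f_{\sigma_N},\mathrm{id})$ has supremum norm and Lipschitz constant at most $\frac1{100}$. Then, for any bits $b_{jn}$ with $n\ge0$, there is a forward orbit whose $j$th component at step $n$ lies in $R_{(b_{jn},v)}$ for some $v=v_{jn}$.*

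*Proof.* Call a graph $u\mapsto(c,s,\varphi)$ over $[-1,1]^N$ *admissible* if its Lipschitz constant is at most $\frac14$, $|c(0)|\le2$ and $|s|\le1$. On such a graph, $|c|\le3$.

Given the current bits, choose every component of $v$ opposite in sign to the corresponding component of $c(0)$, so that $|c(0)+v|\le1$. This determines the symbols $\sigma$.

Over the cube $|u-u_\sigma|\le\frac1{50}$, the first component of $f$ on the graph is $100(u-u_\sigma)+e(u)$, where $\|e\|_\infty$ and $\mathrm{Lip}\,e$ are at most $\frac1{100}$. By the contraction principle, this map has an inverse on $[-1,1]^N$ with Lipschitz constant at most $\frac1{99}$.

The image therefore contains a graph over $[-1,1]^N$ with Lipschitz constant at most $(\frac14+\frac1{100})/99$. On it,
$$|c|\le1+\tfrac14+\tfrac1{100},\qquad |s|\le\tfrac12+\tfrac2{100}.$$
So the new graph is admissible. Iteration gives nested nonempty compact subsets of the initial graph, and any point in their intersection has the required orbit. ∎
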